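\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\nb}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\lec}{\lesssim}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\br}{\langle r\rangle}
\renewcommand{\div}{\mathop{\rm div}}
\newcommand{\curl}{\mathop{\rm curl}}

\begin{document}
\title{Self-Similar Starting Flows of the Navier-Stokes Equations\\ past a Sharp Edge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract}. We prove that the plane Navier-Stokes equations with the no-slip condition have a self-similar starting flow past a semi-infinite plate, and past every acute wedge, at every Reynolds number.

\section{Introduction}

For $\pi<\beta\le2\pi$ let $W=\{(r\cos\theta,r\sin\theta): r>0,\ 0<\theta<\beta\}$. It is the exterior of a solid wedge of angle $2\pi-\beta$. When $\beta=2\pi$ the wedge is a semi-infinite plate, whose two sides we regard as different walls. Consider the Navier-Stokes equations
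\begin{equation}\label{NS}
\pd_tu-\Delta u+u\cdot\nb u+\nb p=0,\quad \div u=0\quad\text{in }W\times(0,\infty),\qquad u|_{\pd W}=0 .
\end{equation}
The potential flow around the edge is
\[
U_0=\nb^\perp\psi_0,\qquad \psi_0=r^n\sin n\theta,\qquad n=\pi/\beta\in[\tfrac12,1).
\]
A {\bf starting flow} is a solution of \eqref{NS} that is asymptotic to $At^mU_0(x)$ far from the edge and as $t\to0$. It is the basic model for the formation of a vortex at a sharp edge.

The outer flow defines the length $(|A|t^{1+m})^{1/(2-n)}$, and viscosity defines the length $\sqrt t$. The square of their ratio is the {\bf Reynolds number}. It is independent of time exactly when
\[
m=-n/2,
\]
and it then equals $|A|^{2/(2-n)}$. This is also the only exponent for which the problem is invariant under the scaling $u\mapsto\lambda u(\lambda x,\lambda^2t)$. We call a starting flow {\bf self-similar} if $u(x,t)=t^{-1/2}U(x/\sqrt t)$. Its profile $U(y)$ solves
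\begin{equation}\label{Leray}
-\Delta U-\tfrac12(U+y\cdot\nb U)+U\cdot\nb U+\nb P=0,\quad\div U=0\quad\text{in }W,\qquad U|_{\pd W}=0,
\end{equation}
and behaves like $AU_0$ at infinity.

The study of starting flows goes back to Prandtl \cite{Pr}. Inviscid similarity models were developed by Rott \cite{Ro} and Pullin \cite{Pu}. Viscous starting flows, with $m\ge0$, have been studied by experiment \cite{PP} and by computation \cite{LT,XN}. To our knowledge there is no existence theorem for the viscous similarity problem.

The closest rigorous results concern self-similar solutions with $(-1)$-homogeneous initial data, whose profiles decay like $1/|y|$. For large data these were constructed in $\R^3$ by Jia and \v Sver\'ak \cite{JS}, in the half space by Korobkov and Tsai \cite{KT}, and by a Galerkin method by Bradshaw and Tsai \cite{BT}. The last two works use that the drift in \eqref{Leray} adds a positive $L^2$ term to the energy identity. In two dimensions this term is absent. The case of $\R^2$ was settled only in 2026, by Albritton, Guillod, Korobkov and Ren \cite{AGKR} and by Gui, Liu and Xie \cite{GLX}; see \cite{GLX2} for discretely self-similar data. Both \cite{AGKR} and \cite{GLX} begin with an identity that bounds the Dirichlet integral by the data. That bound is lost for starting flows, because $U_0$ decays only like $r^{n-1}$ and its strain $r^{n-2}$ is too large for Hardy's inequality. The walls also prevent a direct use of the maximum principle and the vorticity estimates of \cite{AGKR}.

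To state our results we add a Stokes layer to the potential flow. Let $\sigma=n^{-1}r\sin n\theta$, which is comparable to the distance to $\pd W$, and let
\[
h(\sigma)=c_n\int_0^\infty s^{-n}e^{-(\sigma+s)^2/4}\,ds,\qquad k(\sigma)=-\int_0^\sigma h,
\]
where $c_n$ is chosen so that $h(0)=1$. Fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. For $R\ge1$ put
\begin{equation}\label{V-def}
\Psi=\psi_0+nr^{n-1}k(\sigma),\qquad V_R=A\nb^\perp\big(\zeta(r/R)\Psi\big).
\end{equation}
Since $\Psi=nr^{n-1}(\sigma+k(\sigma))$ vanishes to second order on the walls, $V_R|_{\pd W}=0$. Let $H$ be the closure in $H^1(W)$ of the divergence free fields in $C_c^\infty(W)$.

\begin{theorem}[Existence at every Reynolds number]\label{th1}
Let $\frac{3\pi}2<\beta\le2\pi$ and $A\in\R$. Then \eqref{Leray} has a solution $U$, smooth up to the walls away from the edge, with $U-V_1\in H$. The corresponding self-similar solution $u$ of \eqref{NS} satisfies
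\begin{equation}\label{conv}
\int_{W\cap B_1}|t^{n/2}u(x,t)-AU_0(x)|^2dx\le C(\beta,A)\sqrt t\,\log\frac1t,\qquad 0<t<\tfrac12 .
\end{equation}
\end{theorem}

We obtain $U$ as the limit, as $\mu\to0$, of solutions of the damped system
\begin{equation}\label{damped}
-\Delta U-\tfrac12(U+y\cdot\nb U)+U\cdot\nb U+\mu(U-V_1)+\nb P=0,\qquad U-V_1\in H .
\end{equation}
Most of the paper is devoted to the following bound.

\begin{theorem}[A priori bound]\label{th2}
Let $\frac{3\pi}2<\beta\le2\pi$ and $A\in\R$. Every weak solution of \eqref{damped} with $0\le\mu\le1$ satisfies $\norm{U-V_1}_{H^1(W)}\le C(\beta,A)$.
\end{theorem}

The proof is by contradiction, in the tradition of Leray \cite{Le}; see also \cite{KT}. Suppose that $U-V_1$ has a large energy $R^4$. We cut off the outer flow as in \cite{BT}, but at the radius $R$ determined by the solution. The remainder then has Dirichlet integral $O(R^{2+n})$. After rescaling lengths and velocities by $R$, its $L^2$ norm is about one and the norm of its gradient is $O(K)$, with $K=R^{n/2}\to\infty$. This alone gives no compactness.

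The missing information comes from the self-similar Bernoulli function, which was used for backward solutions in \cite{NRS} and for forward solutions in \cite{AGKR}. In place of its maximum principle we use a multiplier that vanishes on the walls, with a correction in a thin strip as in Kato's work \cite{Ka}. It shows that locally the rescaled Bernoulli function is small outside a set of measure $o(K^{-2})$. Consequently the square of the complex velocity, taken relative to the expanding frame, is compact. The sign of the square root cannot jump, by an estimate of Modica-Mortola type \cite{MM}. The velocity therefore converges strongly, and a variant of Rad\'o's theorem \cite{Ra} shows that the limit is zero.

The assumption $\beta>3\pi/2$ is essential to our proof of Lemma \ref{lem:B}. We leave open the range $\pi<\beta\le3\pi/2$, as well as uniqueness and pointwise asymptotics.

In \S2 we study the Stokes layer and the damped system. In \S3 we collect the first estimates for solutions of large energy, and in \S4 we estimate their Bernoulli function. In \S5 we prove the compactness of the rescaled solutions. The two theorems are proved in \S6.

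{\it Notation}. From now on $\frac12\le n<\frac23$ and
\[
\gamma=(2-3n)/4\in(0,\tfrac18].
\]
We write $X\lec Y$ if $X\le CY$ with $C=C(\beta,A)$. We put $a^\perp=(-a_2,a_1)$, $\curl v=\pd_1v_2-\pd_2v_1$ and $W_\rho=W\cap\{\rho/2<r<2\rho\}$. The norm $\norm\cdot_s$ is that of $L^s(W)$ unless another set is specified.

\section{Stokes layer and the damped system}

If $v$ vanishes on the walls, Hardy's inequality on circular arcs gives $\norm{v/\sigma}_2\lec\norm{\nb v}_2$. For such $v$ we also have
\begin{equation}\label{GN}
\norm v_2\lec\rho\norm{\nb v}_2,\quad \norm v_3^3\lec\norm v_2^2\norm{\nb v}_2,\quad\norm v_4^2\lec\norm v_2\norm{\nb v}_2,\quad\norm v_2\lec\norm{\nb v}_1
\end{equation}
on $W_\rho$ and on $W\cap B_\rho$, uniformly in $\rho$. Every $v\in H$ equals $\nb^\perp\psi$ with $\psi|_{\pd W}=0$. On almost every arc,
\begin{equation}\label{Wirt}
\int\psi^2d\theta\le4\int\psi_\theta^2\,d\theta,\qquad\int|\psi/r|^3d\theta\lec\int|v|^3d\theta .
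\end{equation}

Note that $V_R-V_1\in H$. Hence $U$ solves \eqref{damped} if and only if $v=U-V_R\in H$ solves
\begin{equation}\label{v-eq}
\begin{gathered}
-\Delta v-\tfrac12(v+y\cdot\nb v)+v\cdot\nb v+\nb p=g,\\
g=-\mu v-V_R\cdot\nb v-v\cdot\nb V_R-F_R,
\end{gathered}
\end{equation}
where
\[
F_R=-A\nb^\perp\Big[\big(\Delta+\tfrac12y\cdot\nb\big)\big(\zeta(r/R)\Psi\big)-\tfrac n2\psi_0\Big]+V_R\cdot\nb V_R+\mu(V_R-V_1).
\]
Here we have used that $U_0$ is a gradient. We write $\br=(r^2+R^2)^{1/2}$.

\begin{lemma}\label{lem:V}
For $R\ge1$, $0\le\mu\le1$ and $v\in H$,
\begin{align}
\norm{V_R-V_1}_2+\norm{(\br/R)^\gamma F_R}_2&\lec R^n,\label{V1}\\
\norm{(\br/R)^\gamma(V_R\cdot\nb v+v\cdot\nb V_R)}_2&\lec R^{n-1}\norm{\nb v}_2,\label{V2}\\
\int|v|^2|\nb V_R|&\lec R^{n-1}\norm{\nb v}_2^2+R^{n-2}\norm v_2^2.\label{V3}
\end{align}
\end{lemma}

\begin{proof}
The function $k$ is bounded and its derivatives have Gaussian decay. Thus $V_R$, which vanishes for $r\le R$, satisfies
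\[
|V_R|\lec r^{n-1},\qquad|\nb V_R|\lec r^{n-2}+r^{n-1}e^{-\sigma}\lec r^{n-1}/\sigma .
\]
Together with Hardy's inequality this gives \eqref{V2}, \eqref{V3} and the bound for $V_R-V_1$.

Since $t^{-n/2}h(\sigma/\sqrt t)$ solves the heat equation, $h''+\frac\sigma2h'+\frac n2h=0$. Hence $k''+\frac\sigma2k'+\frac{n-1}2k$ is a constant $c$. Using
\[
y\cdot\nb\sigma=\sigma,\qquad|\nb\sigma|^2=1+(1-n^2)\sigma^2/r^2,\qquad\Delta\sigma=(1-n^2)\sigma/r^2,
\]
we find
\[
\big(\Delta+\tfrac12y\cdot\nb\big)\Psi-\tfrac n2\psi_0=nc\,r^{n-1}+r^{n-3}k_1(\sigma),
\]
where $k_1$ and $k_1'$ are bounded. Therefore $|F_R|\lec r^{n-2}+r^{2n-2}e^{-\sigma}$ for $r\ge2R$, and $|F_R|\lec r^{n-1}$ for $r\le2R$. As $4n-4+2\gamma<-1$, we obtain \eqref{V1}.
\end{proof}

We next derive a weighted energy inequality. Put $\tau=\log r$.

\begin{lemma}\label{lem:E}
Let $v=\nb^\perp\psi\in H$ solve \eqref{v-eq}. Let $\chi(\tau)$ be smooth and bounded, with its first three derivatives of size $O(\min(1,r^2))$. Put $\chi_*=|\chi'|+|\chi''|$. Then
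\begin{equation}\label{wE}
\begin{split}
&\int\chi|\nb v|^2+\frac14\iint\big[\chi'(3\psi_\tau^2+\psi_\theta^2)-\chi'''\psi^2\big]d\tau\,d\theta\\
&\qquad\le\int g\cdot\nb^\perp(\chi\psi)+C\int\frac{\chi_*}r\Big[|\nb v|\Big(|v|+\frac{|\psi|}r\Big)+|v|^3\Big].
\end{split}
\end{equation}
In particular there is $R_1=R_1(\beta,A)$ such that, for $R\ge R_1$,
\begin{equation}\label{E}
\norm{\nb v}_2^2+\mu\norm v_2^2\lec R^{n-2}\norm v_2^2+R^n\norm v_2 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\chi=0$ for large $r$. Then $\nb^\perp(\chi\psi)=\chi v+\psi\nb^\perp\chi$ is an admissible test field. Since $v+y\cdot\nb v=\nb^\perp\psi_\tau$, the drift contributes
\[
-\frac12\iint\big[\psi_{\tau\tau}(\chi\psi)_\tau+\chi\psi_{\tau\theta}\psi_\theta\big]d\tau\,d\theta .
\]
Integration by parts in $\tau$ turns this into the second term of \eqref{wE}. The nonlinear term contributes
\[
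-\frac12\int|v|^2v\cdot\nb\chi-\int v\otimes v:\nb(\psi\nb^\perp\chi),
\]
which is $O(\int\chi_*|v|^3/r)$ by \eqref{Wirt}. The viscous term gives the two remaining terms. For general $\chi$ we apply this to $(1-\zeta(r/N))\chi$ and let $N\to\infty$, using $v\in H^1\subset L^3$ and $\psi/r\in L^2$.

For \eqref{E} take $\chi=1$, and use $\int(V_R\cdot\nb v)\cdot v=0$, \eqref{V1} and \eqref{V3}.
\end{proof}

\begin{lemma}\label{lem:ex}
For $0<\mu\le1$ the system \eqref{damped} has a weak solution.
\end{lemma}

\begin{proof}
We use the Galerkin method as in \cite{BT}. Choose $R$ so large that \eqref{V3} gives $\int|v|^2|\nb V_R|\le\frac12\norm{\nb v}_2^2+\frac\mu2\norm v_2^2$. For a divergence free $v\in C_c^\infty(W)$, the fields $v+y\cdot\nb v$ and $(v+V_R)\cdot\nb v$ are orthogonal to $v$. So the difference of the two sides of \eqref{v-eq}, tested with $v$, is at least
\[
\tfrac12\norm{\nb v}_2^2+\tfrac\mu2\norm v_2^2-\norm{F_R}_2\norm v_2 .
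\]
Brouwer's theorem gives Galerkin solutions that are bounded in $H$. A subsequence converges weakly in $H$ and strongly in $L^4_{loc}$ to a weak solution.
\end{proof}

\section{Estimates for solutions of large energy}

In \S3--\S5, $U$ is a weak solution of \eqref{damped} with $0\le\mu\le1$ for which
\[
R:=\norm{U-V_1}_2^{1/2}
\]
is sufficiently large. We take $v=U-V_R$ with this $R$, and put
\[
K=R^{n/2},\qquad D=R^2K^2=R^{2+n}.
\]
By \eqref{V1}, \eqref{E} and \eqref{V2},
\begin{equation}\label{basic}
\begin{gathered}
\norm v_2=R^2+O(R^n),\qquad\norm{\nb v}_2^2+\mu\norm v_2^2\lec D,\\
\norm g_2+\norm{(\br/R)^\gamma(g+\mu v)}_2\lec R^{3n/2}.
\end{gathered}
\end{equation}

We first estimate the energy far from the edge.

\begin{lemma}\label{lem:tail}
There is $M=M(\beta,A)$ such that, for all $\rho\ge R$,
\begin{equation}\label{tail}
\int_{W_\rho}|v|^2\lec\Big(\frac R\rho\Big)^\gamma\Big(R^4+R^{-\gamma}\int_{r<M\sqrt D}r\br^{\gamma-2}|v|^3\Big)\lec\Big(\frac R\rho\Big)^\gamma R^5 .
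\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{wE} with $\chi=\br^\gamma/(\br^\gamma+\rho^\gamma)$. Put $\kappa=\chi(1-\chi)$ and $\lambda=r^2/\br^2$. Then $\lambda'=2\lambda(1-\lambda)$, and differentiation gives
\[
\chi'=\gamma\lambda\kappa,\qquad\chi_*\lec\lambda\kappa,\qquad\chi''\le\tfrac12\chi,\qquad\chi'''\le\gamma^2\chi'+C(1-\lambda)\kappa .
\]
Moreover $\kappa\le\chi\le(\br/\rho)^\gamma$, so that $(1-\lambda)\kappa\le(R/\rho)^\gamma$ and $\chi_*/r\lec(R/\rho)^\gamma/R$.

By \eqref{Wirt}, the double integral term in \eqref{wE} is at least
\[
\frac\gamma8\int\kappa|v|^2-C(R/\rho)^\gamma R^4 .
\]
Also by \eqref{Wirt}, the damping has a favorable sign:
\[
\int v\cdot\nb^\perp(\chi\psi)=\iint\big[\chi(\psi_\tau^2+\psi_\theta^2)-\tfrac12\chi''\psi^2\big]d\tau\,d\theta\ge0 .
\]
By \eqref{basic}, the term containing $g+\mu v$ and the viscous error are both $O((R/\rho)^\gamma R^4)$. Hence
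\[
\int\kappa|v|^2\lec(R/\rho)^\gamma R^4+\int\kappa\,r\br^{-2}|v|^3 .
\]
On each $W_s$ the weight $\kappa$ is comparable to a constant, and $\int_{W_s}|v|^3\lec\sqrt D\int_{W_s}|v|^2$ by \eqref{GN}. So if $M$ is large, the part $r\ge M\sqrt D$ of the last integral is absorbed by the left side. Since $\kappa\gtrsim1$ on $W_\rho$, the first inequality in \eqref{tail} follows. The second follows from $\norm v_3^3\lec R^4\sqrt D\le R^6$.
\end{proof}

We now work between the radii
\[
r_0=D^{-1/2},\qquad N=R^{1+5/\gamma}.
\]
There are $O(\log R)$ dyadic scales between them, and $\norm v_{L^2(W_N)}\lec1$ by \eqref{tail}. We write $X\preceq Y$ if $X\lec(\log R)^CY$. Define
\[
\omega=\curl v,\qquad b=v-\tfrac12y,\qquad\Pi=p+\tfrac12|v|^2-\tfrac12y\cdot v,
\]
where $p$ is normalized to have mean zero on $W_N$. We call $\Pi$ the {\bf Bernoulli function}. Since $v\cdot\nb v=\frac12\nb|v|^2+\omega v^\perp$ and $v+y\cdot\nb v=\nb(y\cdot v)+\omega y^\perp$, equation \eqref{v-eq} reads
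\begin{equation}\label{Pi-eq}
\nb\Pi+\omega b^\perp-\nb^\perp\omega=g .
\end{equation}

\begin{lemma}\label{lem:reg}
For $r_0\le\rho\le2N$ we have
\begin{gather}
|v|\preceq\sqrt D,\qquad|\Pi|\preceq D+\rho\sqrt D\qquad\text{on }W_\rho,\label{sup}\\
\norm{\nb\omega}_{L^2(W_\rho)}+\norm{\nb\Pi}_{L^2(W_\rho)}\preceq D+\rho\sqrt D .\label{H2}
\end{gather}
Moreover $\norm\Pi_{L^2(W_N)}\lec NR^{3n/2}$.
\end{lemma}

\begin{proof}
We use the local $W^{j,s}$ estimates for the steady Stokes system, in the interior and at a flat wall \cite[Ch.~IV]{Ga}. The force is $\frac12(v+y\cdot\nb v)-v\cdot\nb v+g$, which is locally in $L^{3/2}$. The usual bootstrap shows that $v$ and $p$ are smooth up to the walls away from the edge. Each step is a linear estimate followed by a Sobolev embedding. So finitely many steps give $|\nb v|+|\nb p|\le R^C$ for $r_0/16<r<32N$.

For a function $\phi$ with mean $\phi_\rho$ on $W_\rho$, such that $|\nb\phi|\le R^C$ and $\rho\le R^C$, we have
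\begin{equation}\label{BG}
\sup_{W_\rho}|\phi-\phi_\rho|\preceq\norm{\nb\phi}_{L^2(W_\rho)}+1 .
\end{equation}
This is a form of the Brezis-Gallouet inequality. It follows by applying Poincar\'e's inequality to $O(\log R)$ nested dyadic neighborhoods of a point. With \eqref{GN} it gives $|v|\preceq\sqrt D$ for $r_0/4<r<8N$.

On $W\cap\{\rho/4<r<4\rho\}$ the force therefore has $L^2$ norm $\preceq D+\rho\sqrt D$. The scaled $H^2$ estimate yields
\[
\norm{\nb^2v}_{L^2(W_\rho)}+\norm{\nb p}_{L^2(W_\rho)}\preceq D+\rho\sqrt D+\rho^{-1}\norm{\nb v}_2\lec D+\rho\sqrt D .
\]
With \eqref{Pi-eq} this proves \eqref{H2}.

Next, $\nb p=\div(\nb v-v\otimes v+\frac12y\otimes v)-\frac12v+g$. Ne\v cas' inequality $\norm{p-p_\rho}_2\lec\norm{\nb p}_{\dot H^{-1}}$ gives, with all norms taken on $W_\rho$,
\begin{equation}\label{Necas}
\norm{p-p_\rho}_2\lec\norm{\nb v}_2+\norm v_4^2+\rho\norm v_2+\rho\norm g_2 .
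\end{equation}
The right side is $O(\rho D)$ by \eqref{GN} and \eqref{basic}. So the means of $p$ at neighboring dyadic scales differ by $O(D)$. Since $p_N=0$, we get $|p_\rho|\preceq D$. Now \eqref{BG} gives the bound for $\Pi$ in \eqref{sup}. The last assertion follows from \eqref{Necas} with $\rho=N$, because $\norm v_{L^2(W_N)}\lec1$.
\end{proof}

\section{Smallness of the Bernoulli function}

Let $G$ be the even convex function with $G(0)=0$ and $G'(s)=\min(s,R^2)$ for $s\ge0$. It is comparable to $\min(s^2,R^2|s|)$, and it satisfies $|G'|\le R^2$ and $0\le G''\le1$.

\begin{lemma}[Estimate of the Bernoulli function]\label{lem:B}
With $L=RK^{1/3}$,
\begin{equation}\label{B}
\int_{W\cap\{1<r<N\}}G(\Pi)\,(1+r/L)^{-3}\,dy\preceq R^{6-n-2\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
The field $b$ is orthogonal to the inertial term of \eqref{Pi-eq}, and $\div b=-1$. We therefore test \eqref{Pi-eq} with a modification of $G'(\Pi)b$.

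We first choose a radial weight. Let $m(r)=\max_\theta|v(r,\theta)|$. Then $m^2\le2\int|v||\nb v|\,r\,d\theta$, and so
\[
\int_0^\infty m^2dr\lec R^2\sqrt D=L^3 .
\]
Put
\[
\eta(r)=\exp\Big(-\int_0^r\frac{ds}{s/2+L+2m(s)}\Big).
\]
By the Cauchy-Schwarz inequality, $\int_0^\infty m(s)(s+L)^{-2}ds\lec1$. Hence $\eta$ is comparable to $(1+r/L)^{-2}$. Note also that $R\le L\le\sqrt D$.

We next modify $b$ near the walls. Put
\[
d=(L/D)^{1/3},\qquad\Sigma=W\cap\{\sigma<2d\},\qquad B=v-\tfrac12\zeta(\sigma/d)\,y .
\]
Then $B=0$ on the walls, $B=b$ outside $\Sigma$, and $|B|\le m+r/2$. Each circle $\{r={\rm const}\}$ meets $\Sigma$ in a set of length $O(d)$. Since $y\cdot\nb\sigma=\sigma$ and $\zeta'\ge0$, we have $\div B\le-\zeta(\sigma/d)$. Therefore
\begin{equation}\label{coer}
-\div(\eta B)\ge\eta\,\frac{L+m}{r/2+L+2m}-\eta1_\Sigma\ge c\,(1+r/L)^{-3}-\eta1_\Sigma
\end{equation}
for some $c>0$. We also have
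\begin{equation}\label{Bprop}
|\eta'||B|\le\eta,\qquad|b^\perp\cdot B|\le r|v|1_\Sigma,\qquad|\curl B|\lec|\omega|+\frac rd1_\Sigma .
\end{equation}

Let $\varphi=\zeta(r/r_0)(1-\zeta(r/N))$ and $X=\varphi\eta\,G'(\Pi)B$. The field $X$ is Lipschitz, vanishes on the walls, and is supported in $r_0\le r\le2N$. Testing \eqref{Pi-eq} with $X$ gives, with no boundary terms,
\begin{equation}\label{id}
-\int\varphi\,G(\Pi)\div(\eta B)=\int\eta\,G(\Pi)B\cdot\nb\varphi+\int g\cdot X-\int\omega\,b^\perp\cdot X-\int\omega\curl X .
\end{equation}

Three terms are supported in $\Sigma$. The first comes from \eqref{coer}. By \eqref{sup},
\[
\int_\Sigma\varphi\eta\,G(\Pi)\preceq R^2d\int_0^{2N}(D+r\sqrt D)\,\eta\,dr\preceq R^2LdD .
\]
The second is the inertial term. By \eqref{Bprop}, $r\eta\lec L$ and Hardy's inequality,
\[
\int|\omega||b^\perp\cdot X|\lec R^2L\int_\Sigma|\omega||v|\lec R^2LdD .
\]
The third comes from $\curl B$. By the choice of $d$,
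\[
\frac{R^2}d\int_\Sigma r\eta|\omega|\lec\frac{R^2}d\sqrt D\,(dL^3)^{1/2}=R^2LdD .
\]

We claim that all other terms on the right of \eqref{id} are $\preceq D^2$. Consider first the rest of $\int\omega\curl X$. The part $|\omega|$ of $\curl B$ contributes $O(R^2D)$. By \eqref{sup} and \eqref{Bprop}, $|\nb(\varphi\eta)||B|\preceq\eta+D1_{r<2r_0}$, so the derivative of $\varphi\eta$ contributes
\[
\preceq R^2\sqrt D\,(L+Dr_0)\lec R^2D .
\]
On the support of $\varphi$, Lemma \ref{lem:reg} gives $\eta^{1/2}|B|\preceq\sqrt D$ and $\norm{\eta^{1/2}\nb\Pi}_2\preceq D$. So the derivative of $G'(\Pi)$ contributes at most
\[
\int\varphi\eta|\omega||B||\nb\Pi|\preceq D^2 .
\]
Next, by \eqref{basic},
\[
\int|g||X|\lec R^2\norm g_2\big(\norm v_2+\norm{\varphi r\eta}_2\big)\preceq R^{2+3n/2}L^2=R^{4+11n/6}\le D^2 .
\]
Finally consider the term with $\nb\varphi$. The region $r_0<r<2r_0$ contributes $\preceq R^2D\sqrt D\,r_0=R^2D$ by \eqref{sup}. The region $N<r<2N$ contributes
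\[
\preceq(L/N)^2\norm\Pi_{L^2(W_N)}^2\lec L^2R^{3n}\le D^2 .
\]
This proves the claim.

Thus the left side of \eqref{B} is
\[
\preceq R^2LdD+D^2=R^{14/3+8n/9}+R^{4+2n}.
\]
For $n<2/3$ both exponents are at most $5+n/2=6-n-2\gamma$.
\end{proof}

\section{Compactness of the rescaled solutions}

In this section $x=y/R$, $z=x_1+ix_2$ and $r=|x|$, and the sets $W_\rho$ refer to the variable $x$. Define
\[
w=\frac{v_1-iv_2}R,\qquad\Phi=\frac\Pi{R^2},\qquad\varpi=\frac\omega{R^2},\qquad\tilde g=\frac{g_1-ig_2}R,\qquad Q=w(w-\bar z).
\]
By \eqref{basic}, $\norm w_2=1+o(1)$ as $R\to\infty$, and $\norm{\nb w}_2\lec K$. Since $\db w=-i\omega/2$, equation \eqref{Pi-eq} becomes
\begin{equation}\label{Q-eq}
\db Q=-w+\tilde g-2\pd(\Phi+i\varpi).
\end{equation}

Put $\varepsilon=K^{-1}R^{-\gamma/2}$, $\Phi_1=\Phi1_{|\Phi|\le1}$ and $\Phi_2=\Phi-\Phi_1$. Let $1\le\rho\lec K$. With norms taken over $1/R<r<\rho$, we have
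\begin{equation}\label{small}
\begin{gathered}
\norm{\Phi_1}_2\lec\varepsilon\rho,\qquad\norm{\Phi_2}_s^s\lec\varepsilon^2\rho^2K^{2s-2}\quad(1\le s\le2),\\
\norm{\tilde g}_2+\norm\varpi_2+\norm\varpi_{L^2(\pd W)}\lec\varepsilon .
\end{gathered}
\end{equation}
Indeed, $(1+\rho K^{-1/3})^3\lec\rho^2$, so \eqref{B} gives $\int\min(\Phi^2,|\Phi|)\preceq R^{-\gamma}\varepsilon^2\rho^2$. Also $|\Phi|\preceq K^2$ by \eqref{sup}. This proves the first line. The first two norms in the second line are $O(R^{-1})$ by \eqref{basic}. By \eqref{H2} and the trace inequality on dyadic pieces, the integral of $\omega^2$ over the part $1<|y|\lec\sqrt D$ of the walls is $\preceq D^{3/2}$. So the third norm is $\preceq R^{3n/4-1}\le R^{-1/2}$. This suffices, since $\varepsilon\ge R^{-2/5}$.

To use \eqref{Q-eq} up to the walls, we pass to the variable $\xi=\log z=\tau+i\theta$ and put $\hat Q=z^2Q$. We extend functions from the strip $0<\theta<\beta$ to the plane by the rule $f(\bar\xi)=\overline{f(\xi)}$ and by $2\beta$-periodicity in $\theta$. The extension of $\hat Q$ has no jumps because $Q=0$ on the walls. That of $r^2\Phi$ has none because $\Phi$ is real. Hence, in the whole plane,
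\begin{equation}\label{Qhat}
\db_\xi\hat Q=-r^2zw+r^2z\tilde g-2(\pd_\xi-1)(r^2\Phi+ir^2\varpi)+\nu .
\end{equation}
Here each product is extended by the same rule. The measure $\nu$ comes from the jumps of $ir^2\varpi$. It is carried by the lines $\theta\in\beta\Z$ and has density $O(r^2|\varpi|)$.

\begin{lemma}\label{lem:dec}
Fix $C_0\ge1$. For $R$ large and $C_0^{-1}\le\rho\le C_0K$, we can write $Q=q+e_1+e_2$ on $W_\rho$ with $\db q=-w$ and
\begin{gather}
\norm{e_1}_2\lec\varepsilon\rho,\qquad\norm{e_2}_s^s\lec\varepsilon^2\rho^2K^{2s-2}\quad(1<s\le2),\label{e}\\
\norm q_3^3+\norm w_3^3\lec\rho^2,\qquad\norm q_\infty+\rho^{1/3}\norm{\nb q}_3\lec\rho .\label{q}
\end{gather}
All norms are taken on $W_\rho$, and the constants may depend on $C_0$ and $s$. In particular $\norm Q_2\lec\rho$ and, for $\delta>0$,
\begin{equation}\label{meas}
\big|\{x\in W_\rho:|e_1+e_2|\ge\delta\}\big|\lec K^{-2}R^{-2\gamma/3}\rho^2(\delta^{-1}+\delta^{-2}).
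\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal R_j=\{|\tau-\log\rho|<j,\ |\theta|<4\pi j\}$. Take a cutoff function supported in $\mathcal R_3$ and equal to one on $\mathcal R_2$. On distributions supported in $\mathcal R_3$, the Cauchy transform inverts $\db_\xi$. By the Calder\'on-Zygmund theorem it maps $W^{-1,s}$ to $L^s(\mathcal R_3)$ for $1<s<\infty$.

Let $\hat e_2$ be the Cauchy transform of the cutoff times $-2(\pd_\xi-1)(r^2\Phi_2)$. Let $\hat e_1$ be that of the cutoff times all other terms on the right of \eqref{Qhat} except $-r^2zw$. Put $e_j=z^{-2}\hat e_j$ and $q=Q-e_1-e_2$. An $L^2$ density on a line belongs to $H^{-1}$. So, returning to the variable $x$,
\[
\norm{e_1}_2\lec\norm{\Phi_1}_2+\norm\varpi_2+\rho\norm{\tilde g}_2+\rho^{1/2}\norm\varpi_{L^2(\pd W)},\qquad\norm{e_2}_s\lec\norm{\Phi_2}_s,
\]
with norms over $e^{-3}\rho<r<e^3\rho$. Now \eqref{small} gives \eqref{e}. Since $\varepsilon K\le1$, it also gives $\norm{\hat e_j}_{L^2(\mathcal R_3)}\lec\rho^2$.

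On $\mathcal R_2$ the function $\hat q=\hat Q-\hat e_1-\hat e_2$ solves $\db_\xi\hat q=-r^2zw$. Because $\norm w_2\lec1$, we have $\norm{\hat Q}_{L^1(\mathcal R_2)}\lec\rho^2$, and hence $\norm{\hat q}_{L^1(\mathcal R_2)}\lec\rho^2$. The interior estimate for $\db$ gives
\[
\norm{\hat q}_{W^{1,s}(\mathcal R_1)}\lec\norm{r^2zw}_{L^s(\mathcal R_2)}+\rho^2 .
\]
For $s=2$ the right side is $O(\rho^2)$. Thus $\norm q_3^3\lec\rho^2$ and $\norm Q_2\lec\rho$ on $W_\rho$. Since $|w|^3\lec\rho|w|^2+|Q|^{3/2}$, we get $\norm w_3^3\lec\rho^2$. Enlarging $C_0$, we have the last bound at the neighboring scales as well. So for $s=3$ the right side is $O(\rho^3)$, which completes \eqref{q}.

Finally, \eqref{meas} follows from Chebyshev's inequality and \eqref{e} with $s=1+\gamma/2$, since $K^\gamma\le R^{\gamma/3}$.
\end{proof}

We now show that no energy is lost at the edge or at infinity.

\begin{lemma}\label{lem:tight}
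For $0<s\le1\le\rho$,
\[
\int_{r<s}|w|^2\lec s^{1/4}+R^{-1},\qquad\int_{r>\rho}|w|^2\lec\rho^{-\gamma}.
\]
\end{lemma}

\begin{proof}
On the cylinder $\R\times(\R/2\beta\Z)$ let $Y=e^{-\tau/4}\zeta(Rr)(1-\zeta(r))\hat Q$. The symbol of $\db_\xi+\frac18$ is $\frac12(i\lambda-jn+\frac14)$, with $\lambda\in\R$ and $j\in\Z$. Since $n\ge\frac12$, its modulus is at least a constant times $1+|\lambda|+|j|$. Hence
\[
\norm Y_{L^2}\lec\norm{(\db_\xi+\tfrac18)Y}_{H^{-1}}=\big\|e^{-\tau/4}\db_\xi\big[\zeta(Rr)(1-\zeta(r))\hat Q\big]\big\|_{H^{-1}} .
\]
The right side of \eqref{Qhat} contributes $O(1)$ here, by \eqref{small} and $\varepsilon K\le1$. The derivatives of the cutoffs contribute at most a constant times
\[
\norm Q_{L^2(1<r<2)}+R^{-3/4}\norm Q_{L^2(1/R<r<2/R)} .
\]
The first term is $O(1)$ by Lemma \ref{lem:dec}. The second is $\preceq R^{-7/4}K^2\le R^{-1}$ by \eqref{sup}. In the variable $x$ we have shown that
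\[
\int_{2/R<r<1}r^{3/2}|Q|^2\lec1 .
\]
We have $|w|^2\le2|Q|+r^2$. On $r<2/R$, \eqref{GN} gives $\norm w_2^2\lec R^{-2}K^2\le R^{-1}$ and $\norm w_3^3\lec1$. H\"older's inequality now gives the first assertion, and also
\begin{equation}\label{cub0}
\int_{r<1}r|w|^3\lec1 .
\end{equation}

Next let $\rho_1\le\rho\le MK$, where the constant $\rho_1$ is so large that \eqref{q} gives $|q|\le\rho^2/64$ on $W_\rho$. On the set $T=W_\rho\cap\{r/4<|w|<r/2\}$ we have $|Q|\ge r^2/8\ge\rho^2/32$. Hence $|T|\lec K^{-2}R^{-2\gamma/3}$ by \eqref{meas}. The function $\min\{1,(4|w|/r-1)_+\}$ vanishes on the walls, and its gradient is $O(\rho^{-1}(|\nb w|+1)1_T)$. The last inequality in \eqref{GN} gives
\[
\big|W_\rho\cap\{|w|\ge r/2\}\big|^{1/2}\lec\rho^{-1}\big(K|T|^{1/2}+|T|\big)\lec\rho^{-1}R^{-\gamma/3}.
\]
So the set where $r/2\le|w|\le2r$ contributes $O(\rho R^{-2\gamma/3})$ to $\int_{W_\rho}|w|^3$. Outside this set $|w|(|w|+\rho)\lec|Q|$, and therefore
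\[
|w|^3\lec\rho^{-3}|q|^3+\rho^{-1}|e_1|^2+|e_2|^{3/2}.
\]
By \eqref{e}, \eqref{q} and $\rho\lec K$, we conclude that
\[
\int_{W_\rho}|w|^3\lec\rho R^{-2\gamma/3}+\rho^{-1}+\varepsilon^2\rho+\varepsilon^2\rho^2K\lec\rho^{-1}+\rho R^{-2\gamma/3}.
\]
We multiply by $\rho^{\gamma-1}$ and sum over dyadic $\rho$. Using \eqref{cub0} and \eqref{q} for $r\le\rho_1$, we get
\[
\int_{r<MK}r(1+r)^{\gamma-2}|w|^3\lec1+K^\gamma R^{-2\gamma/3}\lec1 .
\]
After rescaling, the first inequality in \eqref{tail} now says that $\int_{W_\rho}|w|^2\lec\rho^{-\gamma}$ for all $\rho\ge1$. Summation gives the second assertion.
\end{proof}

\begin{lemma}\label{lem:cpt}
Suppose that $U_j$ are solutions of \eqref{damped}, with $\mu_j\in[0,1]$, such that $R_j\to\infty$. Then a subsequence of the $w_j$ converges in $L^2(W)$ to a continuous function $w$. The function $f=w-\bar z/2$ satisfies $f^2\in W^{1,3}_{loc}(W)$ and $\db(f^2)=-f$.
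\end{lemma}

\begin{proof}
Put $f_j=w_j-\bar z/2$, so that $f_j^2=Q_j+\bar z^2/4$. Apply Lemma \ref{lem:dec} on each $W_\rho$ with $\rho\in2^\Z$. Along a diagonal subsequence, $q_j$ converges uniformly and weakly in $W^{1,3}$ on each of these sets, and $Q_j-q_j\to0$ in measure. Thus $f_j^2$ converges locally in measure to a continuous function $S\in W^{1,3}_{loc}(W)$. In particular $f_j\to0$ locally in measure on $\{S=0\}$.

Let $S(x_0)=a^2\ne0$, and let $\mathcal D_\pm$ be the closed discs with centers $\pm a$ and radius $|a|/2$. Take a Lipschitz function $\Theta:\mathbb C\to[0,1]$ equal to one on $\mathcal D_+$ and to zero on $\mathcal D_-$. Take a small disc $\mathcal B$ around $x_0$ on which $|S-a^2|<|a|^2/16$. Let $T_j$ be the subset of $\mathcal B$ where $f_j\notin\mathcal D_+\cup\mathcal D_-$. On $T_j$ we have $|f_j^2-a^2|\ge|a|^2/4$, and hence $|Q_j-q_j|\ge|a|^2/8$ for large $j$. By \eqref{meas},
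\[
\int_{\mathcal B}|\nb\Theta(f_j)|\le C\,|T_j|^{1/2}\norm{\nb f_j}_{L^2(\mathcal B)}\le C\,K_j^{-1}R_j^{-\gamma/3}K_j\to0,
\]
with $C$ independent of $j$. By Poincar\'e's inequality, a subsequence of $\Theta(f_j)$ converges in $L^1(\mathcal B)$ to a constant. This constant is $0$ or $1$, since $|T_j|\to0$. So, outside a set whose measure tends to zero, $f_j$ takes values in just one of the two discs. It therefore converges in measure on $\mathcal B$ to a continuous square root of $S$.

Countably many such discs cover $\{S\ne0\}$. A further diagonal subsequence thus converges locally in measure to a function $f$ with $f^2=S$. This function is continuous on $\{S\ne0\}$. It is continuous on all of $W$, because $|f|=|S|^{1/2}$. The $L^3$ bound in \eqref{q} and Lemma \ref{lem:tight} show that $w_j\to w=f+\bar z/2$ in $L^2(W)$. Passing to the limit in $\db q_j=-w_j$ gives $\db(f^2)=-w+\bar z/2=-f$.
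\end{proof}

\section{Existence of self-similar starting flows}

\begin{proof}[Proof of Theorem \ref{th2}]
Suppose that $\norm{U_j-V_1}_2\to\infty$ for some sequence of solutions. Let $w$ and $f$ be given by Lemma \ref{lem:cpt}. Then $\norm w_2=1$.

Where $f\ne0$, it is locally a smooth function of $f^2$. So $2f\db f=-f$ there, that is, $\db f=-\frac12$. In particular $f$ is harmonic on $\{f\ne0\}$. The positive and negative parts of ${\rm Re}\,f$ and ${\rm Im}\,f$ are continuous, and are harmonic where they are positive. Hence they are subharmonic. Locally bounded subharmonic functions belong to $H^1_{loc}$, so $f\in H^1_{loc}(W)$ and $\nb f=0$ almost everywhere on $\{f=0\}$. It follows that
\[
\db w=\db f+\tfrac12=\tfrac12\,1_{\{f=0\}}
\]
is real. Its imaginary part is $-\frac12\curl v_\infty$, where $v_\infty=({\rm Re}\,w,-{\rm Im}\,w)$. Thus $\curl v_\infty=0$.

Since $W$ is simply connected, $v_\infty$ is a gradient. It is therefore orthogonal to all divergence free fields in $C_c^\infty(W)$. But it also lies in the $L^2$ closure of these fields, being a limit of elements of $H$. So $v_\infty=0$, which contradicts $\norm w_2=1$.

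We have shown that $\norm{U-V_1}_2\le C(\beta,A)$. The bound for the gradient follows from \eqref{E}, applied with a fixed radius that depends only on $\beta$ and $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $U_\mu$ be the solutions given by Lemma \ref{lem:ex}. By Theorem \ref{th2}, $U_\mu-V_1$ is bounded in $H$. Along a sequence $\mu\to0$ it converges weakly in $H$ and strongly in $L^4_{loc}$. The limit gives a weak solution $U$ of \eqref{Leray} with $U-V_1\in H$. It is smooth away from the edge, as in the proof of Lemma \ref{lem:reg}.

By \eqref{V-def}, $|V_1-AU_0|\lec r^{n-2}+r^{n-1}e^{-\sigma}$ for $r\ge2$. Hence, for $\rho\ge\sqrt2$,
\[
\int_{W\cap B_\rho}|U-AU_0|^2\lec1+\int_1^\rho r^{2n-2}dr\lec\rho^{2n-1}\log\rho .
\]
The left side of \eqref{conv} is $t^n$ times this integral with $\rho=t^{-1/2}$. This proves \eqref{conv}.
\end{proof}

\begin{thebibliography}{99}

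\bibitem{AGKR} D. Albritton, J. Guillod, M. Korobkov and X. Ren, Forward self-similar solutions to the 2D Navier-Stokes equations, arXiv:2601.03161.

\bibitem{BT} Z. Bradshaw and T.-P. Tsai, Forward discretely self-similar solutions of the Navier-Stokes equations II, Ann. Henri Poincar\'e 18 (2017).

\bibitem{Ga} G. P. Galdi, An introduction to the mathematical theory of the Navier-Stokes equations: Steady-state problems, 2nd ed., Springer, 2011.

\bibitem{GLX} C. Gui, H. Liu and C. Xie, On the forward self-similar solutions to the two-dimensional Navier-Stokes equations, arXiv:2601.03833.

\bibitem{GLX2} C. Gui, H. Liu and C. Xie, Large forward discretely self-similar solutions to the two-dimensional Navier-Stokes equations with rough data, arXiv:2609.28157.

\bibitem{JS} H. Jia and V. \v Sver\'ak, Local-in-space estimates near initial time for weak solutions of the Navier-Stokes equations and forward self-similar solutions, Invent. Math. 196 (2014).

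\bibitem{Ka} T. Kato, Remarks on zero viscosity limit for nonstationary Navier-Stokes flows with boundary, in: Seminar on nonlinear partial differential equations, Springer, 1984.

\bibitem{KT} M. Korobkov and T.-P. Tsai, Forward self-similar solutions of the Navier-Stokes equations in the half space, Anal. PDE 9 (2016).

\bibitem{Le} J. Leray, \'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique, J. Math. Pures Appl. 12 (1933).

\bibitem{LT} P. Luchini and R. Tognaccini, The start-up vortex issuing from a semi-infinite flat plate, J. Fluid Mech. 455 (2002).

\bibitem{MM} L. Modica and S. Mortola, Un esempio di $\Gamma^-$-convergenza, Boll. Un. Mat. Ital. B 14 (1977).

\bibitem{NRS} J. Ne\v cas, M. R\r u\v zi\v cka and V. \v Sver\'ak, On Leray's self-similar solutions of the Navier-Stokes equations, Acta Math. 176 (1996).

\bibitem{Pr} L. Prandtl, \"Uber die Entstehung von Wirbeln in der idealen Fl\"ussigkeit, in: Vortr\"age aus dem Gebiete der Hydro- und Aerodynamik (Innsbruck 1922), Springer, 1924.

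\bibitem{Pu} D. I. Pullin, The large-scale structure of unsteady self-similar rolled-up vortex sheets, J. Fluid Mech. 88 (1978).

\bibitem{PP} D. I. Pullin and A. E. Perry, Some flow visualization experiments on the starting vortex, J. Fluid Mech. 97 (1980).

\bibitem{Ra} T. Rad\'o, \"Uber eine nicht fortsetzbare Riemannsche Mannigfaltigkeit, Math. Z. 20 (1924).

\bibitem{Ro} N. Rott, Diffraction of a weak shock with vortex generation, J. Fluid Mech. 1 (1956).

\bibitem{XN} L. Xu and M. Nitsche, Start-up vortex flow past an accelerated flat plate, Phys. Fluids 27 (2015); arXiv:1404.4585.

\end{thebibliography}

\end{document}
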